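# The Bootstrap for the Operator Norm Is Valid in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\hat\Sigma$ be the sample covariance operator of $n$ centered i.i.d. observations in a real separable Hilbert space, and let $\Sigma$ be the population covariance operator. The non-parametric bootstrap is known to approximate the distribution of $\sqrt n\|\hat\Sigma-\Sigma\|_{\rm op}$ when the effective dimension is small, and it can be inconsistent otherwise. We prove that the failure is always one-sided. With high probability, the bootstrap distribution stochastically dominates the true distribution, up to an error that is polynomially small in $n$ and does not depend on $\Sigma$. Consequently, the unmodified bootstrap confidence ball has asymptotic coverage at least its nominal level, with no condition on the dimension, the effective rank, or the decay of the eigenvalues. The result covers all sub-Gaussian and all log-concave distributions whose quadratic forms are non-degenerate. Non-degeneracy can be dropped if a vanishing correction is added to the radius. The main tool is a one-sided Lindeberg principle, in which the term that grows with the dimension is shown to have a favorable sign.

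## 1. Introduction

Consider centered i.i.d. random elements $X_1,\dots,X_n$ of a real separable Hilbert space $\mathbb H$. Write $\Sigma=\mathbf E(X_1\otimes X_1)$ and $\hat\Sigma=\frac1n\sum_iX_i\otimes X_i$. Efron's bootstrap [8] draws $n$ points with replacement from the data and computes their sample covariance operator $\hat\Sigma^*$. Put
$$T_n=\sqrt n\,\|\hat\Sigma-\Sigma\|_{\rm op},\qquad T_n^*=\sqrt n\,\|\hat\Sigma^*-\hat\Sigma\|_{\rm op}.$$
The main purpose of $T_n^*$ is to provide a computable error bound. If $\hat t_{1-\alpha}$ is its conditional $(1-\alpha)$-quantile, one asserts with confidence $1-\alpha$ that
$$\|\hat\Sigma-\Sigma\|_{\rm op}\le \hat t_{1-\alpha}/\sqrt n. \tag{1.1}$$
This gives a confidence ball for $\Sigma$ and, by Weyl's inequality, simultaneous confidence intervals for all of its eigenvalues.

Existing justifications of (1.1) show that the laws of $T_n$ and $T_n^*$ are close in the Kolmogorov metric, and they all require a low effective dimension. In $\mathbb R^p$, Han, Xu and Zhou [11] need $p=o(n^{1/9})$, up to logarithms. Giessing [10] needs the effective rank $r(\Sigma)=\operatorname{tr}(\Sigma)/\|\Sigma\|_{\rm op}$ to be at most a small power of $n$. Lopes, Erichson and Mahoney [15] assume that $\lambda_j(\Sigma)\asymp j^{-2\beta}$ with $\beta>1/2$, so that $r(\Sigma)$ is bounded. Under the same decay condition, Lopes [14] obtains the rate $n^{-(\beta-1/2)/(2\beta+4+\epsilon)}$ and asks for a theory that does not depend on the decay profile. That paper is our starting point.

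Some restriction on $\Sigma$ is unavoidable in results of this kind. When $p$ is comparable to $n$, standard resampling distorts the extreme eigenvalues [9, 21]. One response has been to change the method. Dette and Rohde [7] resample smaller matrices under a structural condition on the population. Zhang, Jiang and Yao [22] simulate Gaussian data with a specified covariance, assuming independent components and a regular spectral edge.

A second response is to ask only for conservative coverage. Concentration inequalities give valid resampling radii for general norms, at the price of extra factors or remainder terms [2, 16]. Closest in spirit to our work, Deng [5] shows that slightly inflating the bootstrap quantile of a coordinatewise maximum weakens the required relation between $n$ and $\log p$.

These results leave open whether the bound (1.1) becomes false when the bootstrap is inconsistent, or merely cautious. We show that it is the latter.

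**Contributions.**

1. We prove that $\mathbf P(T_n^*\le t\,|X)\le \mathbf P(T_n\le t)+c\,n^{-1/64}$ for all $t$, with high probability, for every $\Sigma$ and in every dimension (Theorem 2.1). Hence (1.1) has coverage at least $1-\alpha-o(1)$, uniformly in $\Sigma$.

2. The model requires only an upper bound on the moments of quadratic forms and a lower bound on their variances. It involves no independence of coordinates, symmetry, or eigenvalue gaps.

3. Without the lower bound on variances, domination still holds up to a shift of size $n^{-1/4+\epsilon}\|\Sigma\|_{\rm op}$. We also prove a reverse inequality, which shows that the conservativeness is of lower order when $r(\Sigma)\le n^{1-\epsilon}$ (Theorem 2.2).

4. The conclusion depends on the resampling scheme. For Gaussian data with $p=n$, the Rademacher multiplier bootstrap can have coverage tending to zero (Section 3.2).

**Proof techniques.** We compare $T_n^*$ with $T_n$ directly, attaching a bootstrap weight to one observation at a time. The centered weights have first three moments close to $0,1,1$. As in Deng and Zhang [6], the first mismatch therefore occurs at fourth order. This term grows with the dimension and cannot be made small, so we determine its sign instead.

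To do so, we smooth the operator norm ball with a resolvent potential, in the tradition of the barrier method [4, 17]. Along the direction of one observation, this potential is the Laplace transform of a positive measure. This is the rank-one case of Stahl's theorem [18] (see also [13]), which Tropp [19, 20] has used to compare matrix sums with Gaussian matrices. It makes the fourth-order mismatch of the potential non-negative.

The potential must then be composed with a cutoff function, which creates terms of both signs. We show that the favorable term absorbs all of these, up to a dimension-free remainder. It also absorbs the fluctuations caused by conditioning on the data. When the effective dimension is large, it absorbs the smoothing error as well. In the remaining case we control that error with a dimension-free anti-concentration inequality for deformed Gaussian orthogonal matrices (Lemma 7.3).

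**Notation and terminology.** We write $\mathbb S^{p\times p}$ for the real symmetric $p\times p$ matrices, $\preceq$ for the Loewner order, and $x_+=\max(x,0)$. Probability conditional on the data is $\mathbf P(\cdot\,|X)$. Constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the parameters $K,\nu,\kappa,\epsilon$ introduced below. In the proofs, $n$ is large,
$$h=n^{-1/2},\qquad q=\log^2 n,$$
and $L$ denotes a factor of the form $C\log^Cn$ that may change between appearances. A quantity is *negligible* if it is $O(n^{-b})$ for every fixed $b$, uniformly over the model. An event is negligible if its probability is.

## 2. Main results

The space $\mathbb H$ and the distribution of $X_1$ may depend on $n$ in any way that respects the following conditions.

**Assumption 2.1 (Data generating model).** *The observations are centered and i.i.d., with $0<\mathbf E\|X_1\|^2<\infty$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the positive eigenvalues of $\Sigma$, with orthonormal eigenvectors $\phi_j$, and put $\zeta_{ij}=\langle X_i,\phi_j\rangle/\sqrt{\lambda_j}$. There are constants $K\geq1$, $\nu>0$ and $\kappa\in(0,1]$, not depending on $n$, such that for every finite $p\le\operatorname{rank}(\Sigma)$ the vector $Z=(\zeta_{11},\dots,\zeta_{1p})$ satisfies the following.*

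*(a) For all $A\succeq0$ and $s\ge2$, $\ \|Z^\top AZ\|_{L^s}\le K\big(\operatorname{tr}A+s^\nu\|A\|_{\rm op}\big)$.*

*(b) For all $A\in\mathbb S^{p\times p}$, $\ \operatorname{var}(Z^\top AZ)\ge\kappa\|A\|_F^2$.*

**Remarks.** Neither condition involves the eigenvalues of $\Sigma$. Condition (b) is the lower bound in Assumption 2.1(c) of [14]. Condition (a) takes the place of the moment bound and the upper variance bound used there. Examples are given in Section 3.

**Theorem 2.1.** *Under Assumption 2.1, there is a constant $c=c(K,\nu,\kappa)$ such that, with probability at least $1-c/n$,*
$$\sup_{t\in\mathbb R}\Big(\mathbf P(T_n^*\le t\,|X)-\mathbf P(T_n\le t)\Big)\le c\,n^{-1/64}.$$

**Theorem 2.2.** *Fix $\epsilon\in(0,1)$, and suppose that Assumption 2.1 holds without condition (b). There is a constant $c=c(K,\nu,\epsilon)$ such that, for each $\delta\in(0,1]$, the following hold for all $t\in\mathbb R$ with probability at least $1-c/n$.*

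*(i) For arbitrary $\Sigma$,*
$$\mathbf P(T_n^*\le t\,|X)\le\mathbf P\big(T_n\le t+\delta\|\Sigma\|_{\rm op}\big)+c\,\delta^{-1}n^{-1/4+\epsilon}.$$

*(ii) If $r=r(\Sigma)\le n$, then*
$$\mathbf P(T_n\le t)\le\mathbf P\big(T_n^*\le t+\delta r^{3/4}\|\Sigma\|_{\rm op}\,\big|X\big)+c\,\delta^{-2}n^{-1/2+\epsilon}.$$

**Corollary 2.3.** *Under Assumption 2.1, for every $\alpha\in(0,1)$,*
$$\mathbf P(T_n\le\hat t_{1-\alpha})\ge1-\alpha-c\,n^{-1/64}.$$
*Without condition (b),*
$$\mathbf P\big(T_n\le\hat t_{1-\alpha}+n^{-1/8}\|\hat\Sigma\|_{\rm op}\big)\ge1-\alpha-c\,n^{-1/8+\epsilon}.$$

**Remarks.** The exponent $1/64$ has not been optimized, and under rapid eigenvalue decay the rate in [14] is faster. The content of Theorem 2.1 is its uniformity over $\Sigma$.

To interpret Theorem 2.2(ii), note that (b) gives
$$\mathbf ET_n^2\ge n\,\mathbf E\|(\hat\Sigma-\Sigma)\phi_1\|^2\ge\tfrac{\kappa}{2}\, r\,\|\Sigma\|_{\rm op}^2.$$
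With $\delta=n^{-1/4+\epsilon}$, the shift in (ii) is $n^{\epsilon}(r/n)^{1/4}$ times the natural scale $\sqrt r\,\|\Sigma\|_{\rm op}$. It is thus of lower order whenever $r\le n^{1-5\epsilon}$.

## 3. Examples of conforming models

### 3.1. Three classes of distributions

**Proposition 3.1.** *Condition (a) holds in each of the following cases, with $K$ and $\nu$ depending only on $K_0$ and $\nu_0$.*

*(i) (Sub-Gaussian.) $\mathbf Ee^{\langle X_1,v\rangle}\le e^{K_0\langle v,\Sigma v\rangle/2}$ for all $v\in\mathbb H$.*

*(ii) (Log-concave.) All finite-dimensional projections of $X_1$ are log-concave.*

*(iii) (Marčenko–Pastur.) $X_1$ is a linear image of a finite vector $\omega$ with independent standardized entries satisfying $\|\omega_j\|_{L^s}\le K_0s^{\nu_0}$ for all $s\ge2$.*

*Condition (b) holds for every Gaussian distribution, and in case (iii) when $\operatorname{var}(\omega_j^2)\ge\kappa$ for all $j$.*

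Both conditions are preserved when $X_1$ is multiplied by an independent, uniformly bounded scalar with unit second moment. Bounded scale mixtures of Gaussian distributions are therefore allowed, even in infinite dimensions.

### 3.2. Limits of the main result

*The absolute value cannot be restored in Theorem 2.1.* Take $X_1\sim N(0,I)$ in $\mathbb R^n$. Then $\|\hat\Sigma\|_{\rm op}\to4$ and $T_n/\sqrt n\to3$ in probability [3]. The largest multiplicity in a bootstrap sample diverges, while $\min_i\|X_i\|^2/n\to1$. Hence $T_n^*/\sqrt n\to\infty$ in probability, and the Kolmogorov distance tends to one.

*Other weights can undercover.* In the same model, let $\varepsilon_i$ be Rademacher multipliers. The matrix $\frac1n\sum_i\varepsilon_iX_iX_i^\top$ is a difference of two positive semidefinite matrices, each with norm tending to $(1+2^{-1/2})^2<3$. Centering the summands at $\hat\Sigma$ changes the norm by $o_{\mathbf P}(1)$. So the coverage of the multiplier ball tends to zero at every fixed level.

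*Without (b), a correction is needed.* Let $X_1$ be a symmetric scalar with $X_1^2=2$ with probability $n^{-2}$, and $X_1^2=1$ otherwise. Then (a) holds, but $\hat t_{1-\alpha}=0<T_n$ with probability tending to one.

### 3.3. Proof of Proposition 3.1

In case (i), the inequality of [12] gives $\mathbf P\big(Z^\top AZ>K_0(2\operatorname{tr}A+3x\|A\|_{\rm op})\big)\le e^{-x}$ for $x>0$. This yields (a) with $\nu=1$.

In case (ii), Paouris' inequality [1] gives $(\mathbf E\|A^{1/2}Z\|^{2s})^{1/2s}\lesssim(\operatorname{tr}A)^{1/2}+s\|A\|_{\rm op}^{1/2}$. This yields (a) with $\nu=2$.

In case (iii), $Z=\Phi^\top\omega$ with $\Phi^\top\Phi=I$. Since $\Phi A\Phi^\top$ has the same trace and norms as $A$, we may take $Z=\omega$. Then
$$\omega^\top A\omega-\operatorname{tr}A=\sum_j\Big(A_{jj}(\omega_j^2-1)+2\omega_j\sum_{i<j}A_{ij}\omega_i\Big)$$
is a sum of martingale differences. Two applications of Burkholder's inequality bound its $L^s$ norm by a multiple of $s^{2+2\nu_0}\|A\|_F$. For $A\succeq0$, this last quantity is at most $\operatorname{tr}A+s^{4+4\nu_0}\|A\|_{\rm op}$, which proves (a). The variance of the sum is $\sum_j\operatorname{var}(\omega_j^2)A_{jj}^2+2\sum_{i\ne j}A_{ij}^2$, which proves both claims about (b). $\square$

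## 4. Outline of the proofs

**Reductions.** Each assertion of Theorems 2.1 and 2.2 compares a non-random distribution function $F$ with a random one $F^*$, up to an error $e_n$. It suffices to prove it for each fixed $t\geq0$, outside a negligible event.

To see this, let $t_l$ be the $l/n$-quantile of $F$, for $1\le l<n$. For a bound $F\le F^*+e_n$, apply the fixed-$t$ statement at each $t_l$. For a bound $F^*\le F+e_n$, let $t\uparrow t_l$ to see that $\{F^*(t_l-)>l/n+e_n\}$ is negligible. A union bound and monotonicity then cover all $t$, at an extra cost of $1/n$.

We may also assume that $\mathbb H=\mathbb R^p$ and $\Sigma\succ0$. Indeed, if the data are projected onto $\phi_1,\dots,\phi_p$, the resulting statistics increase to $T_n$ and $T_n^*$ as $p$ grows. Their distribution functions converge at every point, and our bounds, which do not depend on $p$, pass to the limit by Fatou's lemma. By scaling, we take $\|\Sigma\|_{\rm op}=1$.

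**Whitened data.** Let $Z_i=(\zeta_{i1},\dots,\zeta_{ip})$ and $Y_i=Z_iZ_i^\top-I$. Let $w_i+1$ be the multiplicity of $X_i$ in the bootstrap sample. The weights $w_i$ are independent of the data and sum to zero. For $B\succeq0$, define
$$S=h\sum_{i=1}^nY_i,\qquad S^*=h\sum_{i=1}^nw_iY_i,\qquad \mathcal C(B)=\{A\in\mathbb S^{p\times p}:-B\preceq A\preceq B\}.$$
In the eigenbasis of $\Sigma$, we have $\{T_n\le t\}=\{S\in\mathcal C(t\Sigma^{-1})\}$, and likewise for $T_n^*$ and $S^*$. We measure the complexity of $\mathcal C(B)$ by
$$m(B)=\operatorname{tr}\big((B+I)^{-1}\big).$$

**A decomposition.** For $\delta\in(0,1]$, write
$$\mathbf P(S^*\in\mathcal C(B)\,|X)-\mathbf P(S\in\mathcal C(B))=\widehat{\rm I}_n+{\rm II}_n,$$
where

One-sided comparison: $\quad\widehat{\rm I}_n=\mathbf P(S^*\in\mathcal C(B)\,|X)-\mathbf P(S\in\mathcal C(B+\delta I))$,

Boundary layer: $\quad{\rm II}_n=\mathbf P\big(S\in\mathcal C(B+\delta I)\setminus\mathcal C(B)\big)$.

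Take $B=t\Sigma^{-1}$. Since $B+\delta I\preceq(t+\delta)\Sigma^{-1}$, Theorem 2.2(i) follows from the bound on $\widehat{\rm I}_n$ in Proposition 5.1. Theorem 2.2(ii) follows from Proposition 8.1.

For Theorem 2.1, take $\delta=n^{-1/4+1/63}$ and $\epsilon=\frac1{63}-\frac1{64}$. If $m(B)^3\ge n\delta\log n$, apply Proposition 6.1. Otherwise, add the bounds in Propositions 5.1 and 7.1.

For Corollary 2.3, note that on the event of Theorem 2.1, $\hat t_{1-\alpha}$ is at least the non-random $(1-\alpha-cn^{-1/64})$-quantile of $T_n$. This gives the first claim. The second follows in the same way from Theorem 2.2(i) with $\delta=n^{-1/8}/2$, because $\|\hat\Sigma\|_{\rm op}\ge\frac1n\sum_i\zeta_{i1}^2\ge\frac12$ with probability at least $1-c/n$. $\square$

## 5. The term $\widehat{\rm I}_n$: One-sided comparison

**Proposition 5.1.** *Suppose that (a) holds, and let $B\succeq0$ and $\delta\in(0,1]$. Then $\widehat{\rm I}_n\lesssim\delta^{-1}n^{-1/4+\epsilon}$ outside a negligible event.*

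### 5.1. A smooth barrier

We may assume $\delta\ge n^{-1/4+\epsilon}$. Define
$$k=\lceil20/\epsilon\rceil,\qquad W=\lceil300K\rceil,\qquad\delta_0=\delta n^{-2/k},\qquad\tau=C_0q^\nu h/\delta_0,$$
where the constant $C_0\ge1$ is chosen in Lemma 5.3. Thus $h\le\tau\le n^{-1/4}$.

Fix a smooth function $\psi\ge0$ supported on $[1,2]$ with $\int\psi^3=1$, and let $\chi(x)=\int_x^\infty\psi^3$. Then $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty]$, and
$$\chi'=-\psi^3,\qquad|\chi''|\lesssim\psi^2,\qquad|\chi'''|\lesssim\psi,\qquad|\chi''''|\lesssim1.\tag{5.1}$$
Let $f_\pm(x)=(\delta_0x)^k+\beta_\pm x$, with $\beta_+=Wh/16$ and $\beta_-=h/16$. For $D\succeq0$, define the potential
$$U_D(A)=\operatorname{tr}f_+\big((D-A)^{-1}\big)+\operatorname{tr}f_-\big((D+A)^{-1}\big)$$
when $-D\prec A\prec D$, and $U_D(A)=\infty$ otherwise. Put $F_D=\chi\circ U_D$. This function is non-decreasing in $D$ and satisfies $0\le F_D\le1_{\mathcal C(D)}$.

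We attach the following quantities to a pair $(D,A)$. Let $y\ge0$ be the smallest number for which $u_0:=U_{D+yI}(A)\le3$. If $y>0$ then $u_0=3$, so $F_D(A)=\chi(u_0)$ in all cases. Let
$$G_\pm=(D+yI\mp A)^{-1},\qquad Q_\pm=G_\pm^2f_\pm'(G_\pm),\qquad Q=Q_++Q_-.$$
The bound $u_0\le3$ implies
$$\|G_\pm\|_{\rm op}\le2/\delta_0,\qquad\operatorname{tr}G_\pm\le3/\beta_\pm,\qquad\operatorname{tr}Q\le6k/\delta_0.\tag{5.2}$$

Call $z\in\mathbb R^p$ *good* if $z^\top Mz\le eK(\operatorname{tr}M+q^\nu\|M\|_{\rm op})$ for each $M\in\{G_+,G_-,Q\}$. By (a) and Markov's inequality, $Z_1$ is good with probability at least $1-3e^{-q}$. Since $48eK/W<0.44$, every good $z$ satisfies
$$hz^\top G_+z\le\tfrac12,\qquad hz^\top G_-z\lesssim1,\qquad h(z^\top Qz+\operatorname{tr}Q)\lesssim q^\nu h/\delta_0.\tag{5.3}$$

### 5.2. Proof of Proposition 5.1

**Step 1: Ingredients.** Let $z$ be good for $(D,A)$, and put $Y=zz^\top-I$. Lemma 5.2 below provides a number $0\le\gamma\lesssim1$ and a function $\xi$ such that
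$$F_D(A+whY)-F_D(A)\le\xi(w)\quad\text{for all integers }w,\text{ with equality at }w=1,\tag{5.4}$$
$$\xi(w)=c_1w+c_2w^2+c_3w^3-\tau\gamma^3w_+^3+O\big(\tau^2(\gamma+\tau)^2(1+w^{12})\big),\tag{5.5}$$
$$c_1=h\chi'(u_0)\operatorname{tr}\big((Q_+-Q_-)Y\big),\qquad|c_1|\lesssim\tau,\qquad|c_2|+|c_3|\lesssim\tau(\gamma+\tau).\tag{5.6}$$
The dimension enters these bounds only through $\gamma$, which need not be small.

Next, let $\bar{\mathbf E}$ denote expectation over $w_j$ given $w_1,\dots,w_{j-1}$, and put $\eta_j=q^{12}(n-j+1)^{-1/2}$. Lemma 5.4 provides an event $\mathcal W_j$, determined by $w_1,\dots,w_{j-1}$ and with negligible complement, on which
$$\big(\bar{\mathbf E}w_j,\ \bar{\mathbf E}w_j^2,\ \bar{\mathbf E}w_j^3,\ \bar{\mathbf E}(w_j)_+^3\big)=(0,\,1,\,1,\,1+e^{-1})+O(\eta_j),\qquad\bar{\mathbf E}w_j^{12}\lesssim1+\eta_j.\tag{5.7}$$
The excess $e^{-1}$ is the source of the conservativeness.

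**Step 2: Interpolation.** Take $D=B+\delta I$, and define
$$\mathcal H_j=\mathbf E\Big[F_D\Big(h\sum_{i\le j}w_iY_i+h\sum_{i>j}Y_i\Big)\,\Big|\,Z_1,\dots,Z_j\Big].$$
Then $\mathcal H_0\le\mathbf P(S\in\mathcal C(D))$. By Lemma 5.1 and Markov's inequality, $\mathbf P(S^*\in\mathcal C(B)|X)\le\mathcal H_n+1/n$ outside a negligible event. It remains to bound $\mathcal H_n-\mathcal H_0$ from above.

The matrix $A_j=h\sum_{i<j}w_iY_i+h\sum_{i>j}Y_i$ involves neither $Z_j$ nor $w_j$. Let $\mathbb 1_j$ indicate that $\mathcal W_j$ holds and that $Z_j$ is good for $(D,A_j)$. Let $\xi_j$ and $\gamma_j$ be the corresponding objects from Step 1. Write $\mathbf E'$ for integration over all the weights and $Z_{j+1},\dots,Z_n$, and $\mathbf E_j$ for integration over $Z_j$. Put
$$V_j=\mathbf E'[\mathbb 1_j\xi_j(w_j)],\qquad\bar\gamma_j=\mathbf E_j\mathbf E'[\mathbb 1_j\gamma_j^3].$$
We have $\mathcal H_j=\mathbf E'F_D(A_j+w_jhY_j)$ and $\mathcal H_{j-1}=\mathbf E_j\mathbf E'F_D(A_j+hY_j)$. Subtracting $\mathbf E'F_D(A_j)$ from both and using (5.4) gives
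$$\mathcal H_j-\mathcal H_{j-1}\le(V_j-\mathbf E_jV_j)+\mathbf E_j\mathbf E'\big[\mathbb 1_j(\xi_j(w_j)-\xi_j(1))\big]+\varepsilon_j,\tag{5.8}$$
where $\varepsilon_j=\mathbf E'(1-\mathbb 1_j)+\mathbf E_j\mathbf E'(1-\mathbb 1_j)$ has negligible expectation. In particular, $\sum_j\varepsilon_j\le1/n$ outside a negligible event.

**Step 3: The drift.** When $\mathbb 1_j=1$, the relations (5.5)–(5.7) and Young's inequality give
$$\begin{aligned}\bar{\mathbf E}\xi_j(w_j)-\xi_j(1)-c_1(\bar{\mathbf E}w_j-1)&\le-e^{-1}\tau\gamma_j^3+C\eta_j\tau(\gamma_j+\tau)+C\tau^2(\gamma_j+\tau)^2\\&\le-\tfrac14\tau\gamma_j^3+C\tau(\eta_j^{3/2}+\tau^3).\end{aligned}$$
The coefficient $c_1$ is linear in $Y_j$, so $\mathbf E_jc_1=0$. Hence $\mathbf E_j[\mathbb 1_jc_1]$ is negligible, by (a), (5.2) and the Cauchy–Schwarz inequality. The middle term in (5.8) is therefore at most
$$-\tfrac14\tau\bar\gamma_j+C\tau(\eta_j^{3/2}+n^{-3/4}).$$

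**Step 4: The martingale.** By (5.5)–(5.7),
$$|V_j|\lesssim\tau\big(\eta_j+\tau+\mathbf E'[\mathbb 1_j\gamma_j]\big)\le L\tau.$$
Let $\theta=1/(\tau n^{1/4})$. Then $\theta|V_j|\le1/2$, and so $\mathbf E_j\exp(\theta(V_j-\mathbf E_jV_j))\le\exp(\theta^2\mathbf E_jV_j^2)$. Apply Markov's inequality to the resulting exponential supermartingale. With probability at least $1-e^{-q}$,
$$\sum_j(V_j-\mathbf E_jV_j)\le\theta\sum_j\mathbf E_jV_j^2+q\tau n^{1/4}.$$
By Jensen's and Young's inequalities,
$$\theta\,\mathbf E_jV_j^2\le C\tau n^{-1/4}\big(\eta_j^2+\tau^2+\bar\gamma_j^{2/3}\big)\le\tfrac18\tau\bar\gamma_j+C\tau\big(n^{-1/4}\eta_j^2+n^{-3/4}\big).$$
Finally, $\sum_j\eta_j^{3/2}\le Ln^{1/4}$ and $\sum_j\eta_j^2\le L$. Summing (5.8), we find that outside a negligible event,
$$\mathcal H_n-\mathcal H_0\le L\tau n^{1/4}-\tfrac18\tau\sum_j\bar\gamma_j.\tag{5.9}$$
Since $L\tau n^{1/4}\lesssim\delta^{-1}n^{-1/4+\epsilon}$, the proposition follows. $\square$

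### 5.3. Supporting lemmas

**Lemma 5.1.** *The event $\{S^*\in\mathcal C(B),\ F_{B+\delta I}(S^*)<1\}$ is negligible.*

*Proof.* Let $b_+=W$ and $b_-=1$. On $\{S^*\in\mathcal C(B)\}$, the matrices $G_\pm^*=(B+\delta I\mp S^*)^{-1}$ have norm at most $1/\delta$. Suppose that $b_\pm h\operatorname{tr}G_\pm^*\le4$ for both signs. Then $\beta_\pm\operatorname{tr}G^*_\pm\le1/4$ and $\operatorname{tr}(\delta_0G_\pm^*)^k\le n^{-2}\operatorname{tr}G_\pm^*\le1/4$, so $F_{B+\delta I}(S^*)=1$. It is thus enough to fix a sign, write $b=b_\pm$, and show that
$$\mathcal E=\{S^*\in\mathcal C(B),\ bh\operatorname{tr}G_\pm^*>4\}$$
is negligible.

The number of indices with $w_i=\pm b$ has mean of order $n$. By the bounded differences inequality, it is at least $J=\lceil q\rceil$ outside a negligible event. Condition on such weights, and relabel so that $w_1=\dots=w_J=\pm b$. For $0\le l\le J$, the matrix
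$$C_l=B+\delta I\mp S^*+bh\sum_{l<i\le J}Z_iZ_i^\top$$
does not depend on $Z_{l+1},\dots,Z_J$.

On $\mathcal E$, the matrix $C_J^{-1}-C_l^{-1}$ is positive semidefinite, with rank at most $J$ and norm at most $1/\delta$. Hence $bh\operatorname{tr}C_l^{-1}\ge4-bhJ/\delta\ge2$. Also, $C_l=C_{l-1}-bhZ_lZ_l^\top\succ0$ forces $bhZ_l^\top C_{l-1}^{-1}Z_l<1$. So on $\mathcal E$,
$$C_{l-1}\succ0\quad\text{and}\quad Z_l^\top C_{l-1}^{-1}Z_l<\tfrac12\operatorname{tr}C_{l-1}^{-1}\qquad\text{for }l=1,\dots,J.$$
Reveal $(Z_i)_{i>J}$, and then $Z_1,\dots,Z_J$ in order. By (a) with $s=2$ and the Paley–Zygmund inequality, each of these $J$ events has conditional probability at most $1-c$. The probability that all occur is at most $(1-c)^J$, which is negligible. $\square$

The next two lemmas use the function
$$E_4(x)=e^x-1-x-\tfrac{x^2}2-\tfrac{x^3}6=\tfrac12|x|^3\int_0^1(1-v)^2\,|e^{vx}-1|\,dv.$$
The integral formula shows that $E_4(x)\gtrsim|x|^3\min(|x|,1)$, and that $E_4(wx)\ge w^3E_4(x)$ for $w\ge1$. Consequently,
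$$E_4(wx)\ge w_+^3E_4(x)\qquad(w\in\mathbb Z),\tag{5.10}$$
$$|x|^j\le\rho^{j-1}|x|+C\rho^{j-4}E_4(x)\qquad(j=2,3,\ \ 0<\rho\le1).\tag{5.11}$$

**Lemma 5.2.** *For good $z$, the relations (5.4)–(5.6) hold with $\tau\gamma^3=\psi(u_0)^3R$, where $R$ is defined in Lemma 5.3.*

*Proof.* Let $u$ and $\mu$ be as in Lemma 5.3. Put $\rho=(R/\tau)^{1/3}\le1$, so that $\gamma=\psi(u_0)\rho$, and put $a_j=\frac1{j!}\int x^jd\mu$. By (5.11), we have $|a_j|\lesssim\tau\rho^{j-1}$ for $j=1,2,3$. (If $R=0$, then $\mu$ is concentrated at zero and this is trivial.) Define
$$P(w)=a_1w+a_2w^2+a_3w^3+Rw_+^3,\qquad\xi(w)=\chi(u_0+P(w))-\chi(u_0).$$
By (5.10), $u(w)\ge u_0+P(w)$ for all integers $w$, with equality at $w=1$. Therefore
$$F_D(A+whY)\le\chi(u(w))\le\chi(u_0+P(w)).$$
At $w=1$, both inequalities are equalities if $y=0$. If $y>0$, all three terms vanish at $w=1$, because $u_0+P(1)=3+O(\tau)$. This proves (5.4).

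With errors measured in units of $1+w^{12}$, we have
$$P^2=a_1^2w^2+2a_1a_2w^3+O(\tau^2\rho^2),\qquad P^3=a_1^3w^3+O(\tau^3\rho),\qquad P^4=O(\tau^4).$$
Insert these into the Taylor expansion of $\chi$ at $u_0$. By (5.1), the errors contribute $O(\tau^2\gamma^2+\tau^3\gamma+\tau^4)$, and the coefficient of $w_+^3$ is $-\psi(u_0)^3R$. The remaining coefficients are
$$c_1=\chi'a_1,\qquad c_2=\chi'a_2+\tfrac12\chi''a_1^2,\qquad c_3=\chi'a_3+\chi''a_1a_2+\tfrac16\chi'''a_1^3.$$
Since $a_1=u'(0)=h\operatorname{tr}((Q_+-Q_-)Y)$, this gives (5.5) and (5.6). $\square$

**Lemma 5.3.** *Let $z$ be good, let $Y=zz^\top-I$, and let $u(w)=U_{D+yI}(A+whY)$. Then $u$ is finite on $[0,1]$, and there is a positive measure $\mu$ on $\mathbb R$ such that $u(w)=\int e^{wx}d\mu(x)$ whenever $u(w)<\infty$. If $C_0$ is large enough, then*
$$\int|x|\,d\mu\le h(z^\top Qz+\operatorname{tr}Q)\le\tau\qquad\text{and}\qquad R:=\int E_4\,d\mu\le\tau.$$

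*Proof.* For each sign, let $C(s_1,s_2)=G_\pm^{-1}-s_1hzz^\top-s_2hI$. Where this matrix is positive definite, put $\Phi_\pm(s_1,s_2)=\operatorname{tr}f_\pm(C(s_1,s_2)^{-1})$. On that domain, for each integer $l\ge1$,
$$\operatorname{tr}C(s_1,s_2)^{-l}=\frac1{(l-1)!}\int_0^\infty v^{l-1}e^{s_2hv}\operatorname{tr}\exp\big(-vG_\pm^{-1}+s_1hvzz^\top\big)\,dv.$$
By Lemma 9.1, it follows that $\Phi_\pm(s_1,s_2)=\int e^{s_1x_1+s_2x_2}d\pi_\pm$ for a positive measure $\pi_\pm$ on $[0,\infty)^2$. Since $u(w)=\Phi_+(w,-w)+\Phi_-(-w,w)$, we may take $\mu$ to be the sum of the images of $\pi_\pm$ under $x=\pm(x_1-x_2)$.

Fix a sign, and define
$$\Theta_j(w)=\int(x_1+x_2)^je^{wx}d\pi_\pm=\big[(\partial_1+\partial_2)^j\Phi_\pm\big](\pm w,\mp w).$$
Then $\Theta_1(0)=h(z^\top Q_\pm z+\operatorname{tr}Q_\pm)$. Together with (5.3), this gives the bound on $\int|x|d\mu$.

Now let $G=C(\pm w,\mp w)^{-1}$ and $\sigma_a=z^\top G^az$. A partial derivative of order $j$ of $\operatorname{tr}G^l$ is $h^j$ times a sum of boundedly many terms. Each term is either $\operatorname{tr}G^{l+j}$, or a product $\sigma_{a_1}\cdots\sigma_{a_b}$ with $b\le j$, all $a_i\ge1$, and $\sum_i a_i=l+j$. The sequence $(\sigma_a)$ is log-convex, so such a product is at most
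$$\sigma_1^{b-1}\sigma_{l+j-b+1}\le\sigma_1^{b-1}\|G\|_{\rm op}^{j-b}\sigma_{l+1}.$$
It follows that
$$\Theta_j(w)\lesssim\big(hz^\top Gz+h\|G\|_{\rm op}\big)^{j-1}\Theta_1(w),\qquad j\le4.\tag{5.12}$$

For $w\in[0,1]$, the bounds (5.2) and (5.3) give $C(\pm w,\mp w)\succeq\frac12G_\pm^{-1}$. So $u(w)$ is finite, and the prefactor in (5.12) is $O(1)$. Since $|\Theta_1'|\le\Theta_2\lesssim\Theta_1$, Grönwall's inequality yields $\Theta_4(w)\lesssim\Theta_1(w)\lesssim\Theta_1(0)$ on $[0,1]$. By Taylor's theorem, $R=u''''(w)/24$ for some $w\in[0,1]$. Hence $R\lesssim q^\nu h/\delta_0$, with a constant that does not involve $C_0$. $\square$

**Lemma 5.4.** *There are events $\mathcal W_j$ with the properties stated in Step 1.*

*Proof.* Let $l=n-j+1$ and $\Lambda=n-\sum_{i<j}(w_i+1)$. Then $\Lambda\sim{\rm Binomial}(n,l/n)$. By Bernstein's inequality, $\mathcal W_j=\{|\Lambda-l|\le q\sqrt l\}$ has negligible complement. Given the earlier weights, $w_j+1\sim{\rm Binomial}(\Lambda,1/l)$.

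On $\mathcal W_j$, the first twelve factorial moments of this distribution are $1+O(\eta_j)$, and its mass at zero is $e^{-1}+O(\eta_j)$. These match the Poisson$(1)$ distribution, whose second and third central moments equal one. Since $(w_j)_+^3=w_j^3+1\{w_j=-1\}$, we obtain (5.7). $\square$

## 6. The term ${\rm II}_n$ at high complexity: Absorption

**Proposition 6.1.** *Suppose that (a) and (b) hold, and that $m(B)^3\ge n\delta\log n$. Then $\widehat{\rm I}_n+{\rm II}_n\lesssim\delta^{-1}n^{-1/4+\epsilon}$ outside a negligible event.*

*Proof.* We use the negative term in (5.9) to move the barrier. Put $D_j=B+(j\delta/n)I$, and repeat Section 5.2 with $D_j$ in place of $D$ in the definitions of $\mathcal H_j$, $\mathbb 1_j$, $\xi_j$ and $\gamma_j$. Then $\mathcal H_n$ is unchanged, but now $\mathcal H_0\le\mathbf P(S\in\mathcal C(B))$. In (5.8), the term $\varepsilon_j$ at most doubles, and there is an additional term
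$$\mathbf E_j\mathbf E'\big[\mathbb 1_j\,(F_{D_j}-F_{D_{j-1}})(A_j+hY_j)\big].$$
By Lemma 6.1, this is at most $\frac18\tau\bar\gamma_j+C\tau^4$. Adding these terms to (5.9) gives $\mathcal H_n-\mathcal H_0\le L\tau n^{1/4}$. $\square$

**Lemma 6.1.** *In the setting above, fix $j$ and $A$. Let $z$ be distributed as $Z_1$, let $Y=zz^\top-I$, and let $\mathbb 1$ indicate that $z$ is good for $(D_j,A)$. Then*
$$\mathbf E\big[\mathbb 1\,(F_{D_j}-F_{D_{j-1}})(A+hY)\big]\le\tfrac18\tau\,\mathbf E[\mathbb 1\gamma^3]+C\tau^4.$$

*Proof.* If $y>0$, then $F_{D_j}(A+hY)=0$ for good $z$, as shown in the proof of Lemma 5.2. So we may assume $y=0$.

For good $z$ and $0\le s\le\delta/n$, the bounds (5.2) and (5.3) give $D_j-sI\mp(A+hY)\succeq\frac12G_\pm^{-1}$. The derivative of $s\mapsto U_{D_j-sI}(A+hY)$ is therefore at most $2^{k+1}\operatorname{tr}Q$. This function starts at $u_0+O(\tau)$, and $(\delta/n)\operatorname{tr}Q\lesssim\tau$. Since $\psi$ is Lipschitz,
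$$(F_{D_j}-F_{D_{j-1}})(A+hY)\lesssim\tfrac\delta n\,(\psi(u_0)+\tau)^3\operatorname{tr}Q\lesssim\tfrac\delta n\,\psi(u_0)^3\operatorname{tr}Q+\tau^4.$$
Recall that $\tau\gamma^3=\psi(u_0)^3R$, and that $h^4m(B)^3\ge(\delta/n)\log n$ by hypothesis. It therefore suffices to prove
$$\mathbf E[\mathbb 1R]\gtrsim h^4m(B)^3\operatorname{tr}Q.\tag{6.1}$$

The map $G\mapsto\operatorname{tr}f_\pm(G)$ is convex on positive matrices, so
$$\int x^2d\mu=u''(0)\ge2h^2\sum_\pm\operatorname{tr}(Q_\pm YG_\pm Y).$$
In an eigenbasis of $G_\pm$, the trace equals $\sum_{a,b}(Q_\pm)_{aa}(G_\pm)_{bb}Y_{ab}^2$. Condition (b) gives $\mathbf EY_{ab}^2\ge\kappa/2$, and (a) gives $\mathbf EY_{ab}^4\lesssim1$. Hence $\mathbf E[\mathbb 1Y_{ab}^2]\ge\kappa/4$. Moreover, $D_j\mp A\preceq2D_j\preceq2(B+I)$, so $\operatorname{tr}G_\pm\ge m(B)/2$. Together with Lemma 5.3, this yields
$$\mathbf E\Big[\mathbb 1\int x^2d\mu\Big]\ge\tfrac\kappa4h^2m(B)\operatorname{tr}Q,\qquad\mathbf E\Big[\mathbb 1\int|x|\,d\mu\Big]\le2h\operatorname{tr}Q.$$
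Apply (5.11) with exponent $2$ and $\rho=\kappa hm(B)/16$. This is allowed because $hm(B)\le2h\operatorname{tr}G_+\le96/W$. The result is $\frac\kappa8h^2m(B)\operatorname{tr}Q\le C\rho^{-2}\mathbf E[\mathbb 1R]$, which is (6.1). $\square$

## 7. The term ${\rm II}_n$ at low complexity: Anti-concentration

In this section, set
$$a=\tfrac1{63},\quad\delta=n^{-1/4+a},\quad m=n^{1/4+a/3}\log n,\quad M=n^{1/4+4a/3},\quad n_0=\lceil n^{3/4-5a}\rceil.$$
For a symmetric matrix $H$, let $v(H)=\operatorname{tr}((-H)^{-1})$ if $H\prec0$, and $v(H)=\infty$ otherwise.

**Proposition 7.1.** *Suppose that (a) and (b) hold, and that $m(B)^3<n\delta\log n$. Then ${\rm II}_n\le Ln^{-a}$.*

*Proof.* The hypothesis implies $m(B)\le m$. Fix a sign and let $H=\pm S-B$. It suffices to bound $\mathbf P(0<\lambda_{\max}(H)\le\delta)$. Define the function
$$g(H)=\chi\Big(\frac{v(H-2\delta I)}M\Big)\Big[1-\chi\Big(\frac{v(H)}{6M}\Big)\Big].$$
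It takes values in $[0,1]$, and it equals one when $0<\lambda_{\max}(H)\le\delta$ and $v(H-2\delta I)\le M$.

Let $\tilde H$ be obtained from $H$ by replacing $Y_1,\dots,Y_{n_0}$ with independent centered Gaussian matrices having the same covariance. Lemmas 7.1 and 7.2 give
$$\mathbf P(0<\lambda_{\max}(H)\le\delta)\le\mathbf Eg(\tilde H)+Ln^{-a}.$$
If $\lambda_{\max}(\tilde H)\le-\delta$, then $v(\tilde H)\le3v(\tilde H-2\delta I)$, and so $g(\tilde H)=0$. Hence $g(\tilde H)>0$ implies
$$-\delta<\lambda_{\max}(\tilde H)<2\delta\qquad\text{and}\qquad v(\tilde H-2\delta I)\le2M.\tag{7.1}$$

By (b), $\tilde H$ has the law of $\varsigma(A+\Gamma)$, where $\varsigma=\sqrt{\kappa n_0/n}$, the matrix $\Gamma$ is standard Gaussian on $\mathbb S^{p\times p}$, and $A$ is independent of $\Gamma$. Let $\eta=(2M\varsigma)^{-1/3}$. Then $\eta\le1$ and $\eta\varsigma\asymp n^{-1/6-19a/9}$, so $\eta\varsigma\ge3\delta$.

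On the event (7.1), the largest eigenvalue $\lambda_1$ of $A+\Gamma$ lies in a fixed interval of length $3\delta/\varsigma$, and $\lambda_1+\eta\ge2\delta/\varsigma$. The eigenvalues of $A+\Gamma$ therefore satisfy $\sum_j(\lambda_1+\eta-\lambda_j)^{-1}\le2M\varsigma=\eta^{-3}$. Applying Lemma 7.3 conditionally on $A$,
$$\mathbf Eg(\tilde H)\lesssim\Big(\frac\delta{\eta\varsigma}\Big)^{1/2}\asymp n^{-1/24+14a/9}\le n^{-a}.\qquad\square$$

### 7.1. The resolvent near the edge

**Lemma 7.1.** $\ \mathbf P\big(0<\lambda_{\max}(H)\le\delta,\ v(H-2\delta I)>M\big)\le Ln^{-a}$.

*Proof.* We bound, from above and from below, the effect of one extra observation on the largest eigenvalue. Let $z=Z_{n+1}$ be a further independent copy, and put $Y=Y_{n+1}=zz^\top-I$ and $S'=S+hY$. With $b=q^2m$, define
$$\ell(A)=\max\big\{u^\top(A-B)u:\ \|u\|\le1,\ u^\top Bu\le b\big\},$$
$$N(A)=\big\|(B+bI)^{-1/2}A(B+bI)^{-1/2}\big\|_{\rm op}.$$
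If $N(A)\le1/2$, then every unit vector with $u^\top(A-B)u\ge0$ satisfies $u^\top Bu\le b$. In that case, $\ell(A)=\lambda_{\max}(A-B)_+$.

Apply Lemma 9.2 to the vectors $(B+bI)^{-1/2}Z_i$. By (a), the $L^q$ norms of $N(S)$ and $N(S')$ are $O\big(\sqrt{qm/b}+qmh\big)=o(1)$. Hence $N(S)$ and $N(S')$ are at most $1/2$ outside a negligible event.

*Upper bound.* Let $u$ and $u'$ be maximizers for $\ell(\pm S)$ and $\ell(\pm S')$, chosen as functions of $S$ and $S'$ respectively. Define
$$\Delta=\ell(\pm S')-\ell(\pm S)\mp hu^\top Yu\ \ge0.$$
For each $i\le n+1$, we have $\ell(\pm S')-\ell(\pm(S'-hY_i))\le\pm h\,u'^\top Y_iu'$. The left side has expectation $\mathbf E\Delta$. Summing over $i$ gives
$$(n+1)\,\mathbf E\Delta\le\mathbf E|u'^\top S'u'|\le2b\,\mathbf EN(S')\le2b.\tag{7.2}$$

*Lower bound.* Let $\mathcal E$ be the intersection of the event in the lemma with $\{N(S)\le1/2\}$. On $\mathcal E$, the vector $u$ is a unit eigenvector for $\lambda=\lambda_{\max}(H)$. For $x\ge\delta$, let $G$ equal $((\lambda+x)I-H)^{-1}$ on $u^\perp$, with $Gu=0$. At $x=\delta$, its trace exceeds $M-1/\delta\ge M/2$. We may thus choose $x\ge\delta$ so that $\operatorname{tr}G=M/2$. Put
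$$\Upsilon=u^\top YGYu=(z^\top u)^2\,z^\top Gz.$$
Outside a negligible event, we have $N(S')\le1/2$, $(z^\top u)^2\le L$, and $z^\top Gz\le LM$. We claim that these bounds imply $\Delta\ge h^2\Upsilon/2$. This is clear if $\Delta>\delta/2$, since $h^2\Upsilon\le\delta$.

Suppose instead that $\Delta\le\delta/2$. As $\ell(\pm S')\ge\lambda_{\max}(H\pm hY)$, the matrix $\Pi=(\lambda\pm hu^\top Yu+\Delta)I-H\mp hY$ satisfies
$$0\preceq\Pi\preceq(\lambda+x)I-H+hzz^\top.$$
Evaluate its quadratic form at $u\pm hGYu$, using the upper bound for the term that is quadratic in $GYu$. Since $(z^\top GYu)^2\le\Upsilon\,z^\top Gz$, we get
$$0\le\Delta-2h^2\Upsilon+h^2\Upsilon\,(1+hz^\top Gz).$$
The claim follows because $hz^\top Gz\le1/2$.

Expanding in an eigenbasis of $G$ and using (b), we have $\mathbf E[\Upsilon\,|S]\ge\kappa M/4$ on $\mathcal E$. Also, $\mathbf E[\Upsilon^2|S]\lesssim M^2$ by (a). Hence $\mathbf E\Delta\ge\frac18\kappa h^2M\,\mathbf P(\mathcal E)$, up to a negligible term. Comparing with (7.2) gives $\mathbf P(\mathcal E)\lesssim b/M\le Ln^{-a}$. $\square$

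### 7.2. Inserting a Gaussian component

**Lemma 7.2.** $\ |\mathbf Eg(H)-\mathbf Eg(\tilde H)|\lesssim n_0h^3M^3\asymp n^{-a}$.

*Proof.* Fix $M'\in\{M,6M\}$ and a symmetric matrix $A$. We claim that there is a matrix $G\succeq0$, with $\operatorname{tr}G\le3M'$, for which the following holds. As a function of $E\in\mathbb S^{p\times p}$, and with $x=\|G^{1/2}EG^{1/2}\|_F$, the quantity $\chi(v(A+E)/M')$ is the sum of a constant, a linear form of size $O(x)$, a quadratic form of size $O(x^2)$, and a remainder of size $O(x^3)$. Since $\chi$ is bounded, the remainder needs to be checked only for $x\le1/3$.

If $v(A)\le3M'$, take $G=(-A)^{-1}$. For $x\le1/3$ and $s\in[0,1]$, the $j$th derivative of $v(A+sE)=\operatorname{tr}\big(G(I-sG^{1/2}EG^{1/2})^{-1}\big)$ is $O(M'x^j)$. The claim follows from Taylor's theorem.

If $v(A)>3M'$, take $G=(yI-A)^{-1}\succ0$, with $y>0$ chosen so that $\operatorname{tr}G=3M'$. For $x\le1/3$, we have $v(A+E)\ge v(A+E-yI)\ge\frac34\operatorname{tr}G>2M'$. So the function vanishes there, and the claim holds with only a remainder term.

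Multiplying the expansions of the two factors of $g$ gives an expansion of the same type for $g(A+E)$, with $x$ replaced by the sum of two such quantities. For $E=\pm hY_1$, we have $x\le h(Z_1^\top GZ_1+\operatorname{tr}G)$, so $\mathbf Ex^3\lesssim h^3M^3$ by (a). For the Gaussian counterpart, $\mathbf Ex^2$ is the same, and $\mathbf Ex^3\lesssim(\mathbf Ex^2)^{3/2}$. The linear and quadratic terms have equal expectations in the two cases. Replacing the $n_0$ summands one at a time proves the lemma. $\square$

### 7.3. Anti-concentration for a deformed Gaussian matrix

**Lemma 7.3.** *Let $A\in\mathbb S^{p\times p}$ be arbitrary, and let $\Gamma$ have density proportional to $e^{-\|\Gamma\|_F^2/2}$ on $\mathbb S^{p\times p}$. Let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues of $A+\Gamma$. There is an absolute constant $C$ such that, for every $\eta\in(0,1]$ and every interval $\mathcal I$,*
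$$\mathbf P\Big(\lambda_1\in\mathcal I,\ \ \sum_{j\ge2}\frac1{\lambda_1+\eta-\lambda_j}\le\eta^{-3}\Big)\le C\sqrt{|\mathcal I|/\eta}.$$

*Proof.* We may assume $p\ge2$ and $0<|\mathcal I|\le\eta$. The ordered eigenvalues have a density $\varrho$ proportional to
$$\prod_{i<j}(\lambda_i-\lambda_j)\;e^{-\|\lambda\|^2/2+\Psi(\lambda)},\qquad\Psi(\lambda)=\log\int e^{\operatorname{tr}(AO\,{\rm diag}(\lambda)O^\top)}dO,$$
where $dO$ is Haar measure on the orthogonal group. The function $\Psi$ is convex and symmetric, so $\partial_1\Psi\ge\partial_j\Psi$ whenever $\lambda_1\ge\lambda_j$. With all sums over $j\ge2$, put
$$d_j=\lambda_1-\lambda_j,\quad g_j=\frac1{d_j+\eta},\quad m_l=\sum g_j^l,\quad\Xi=\sum\Big(\frac1{d_j}-g_j\Big),\quad\sigma^2=\sum\frac1{d_j^2}.$$
Note that $\Xi\ge\eta m_2$.

*Step 1: Integration by parts.* Consider the vector field $V=(m_2,-g_2^2,\dots,-g_p^2)$ and the cutoff $\bar\chi=\chi(\eta^3m_1)$. Since $\varrho$ vanishes on the boundary of the ordered region,
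$$\mathbf E\big[V\cdot\nabla\bar\chi+\bar\chi\,(\operatorname{div}V+V\cdot\nabla\log\varrho)\big]=0.$$
The field increases every gap $d_j$, so $V\cdot\nabla\bar\chi\ge0$. Direct calculation gives
$$\operatorname{div}V=-4m_3,\qquad V\cdot\nabla\Psi=\sum g_j^2(\partial_1\Psi-\partial_j\Psi)\ge0,\qquad-V\cdot\lambda=-\sum g_j^2d_j\ge-m_1.$$
Using $g_i-g_j=(\lambda_i-\lambda_j)g_ig_j$, we also have
$$\sum_{1\le i<j\le p}\frac{V_i-V_j}{\lambda_i-\lambda_j}=\sum_{j\ge2}\frac{m_2+g_j^2}{d_j}-(m_1m_2-m_3)\ge m_2\Xi+2m_3.$$
Hence $\mathbf E[\bar\chi m_2\Xi]\le\mathbf E[\bar\chi(m_1+2m_3)]$. Now $m_1\le2\eta^{-3}$ when $\bar\chi>0$, and
$$2m_3\le2m_2/\eta\le\tfrac12\eta m_2^2+2\eta^{-3}\le\tfrac12m_2\Xi+2\eta^{-3}.$$
All these expectations are finite, because each $1/d_j$ is integrable. We conclude that $\mathbf E[\bar\chi m_2\Xi]\le8\eta^{-3}$.

*Step 2: The tail of $\sigma$.* Suppose that $\sigma>x/\eta$, where $x\ge1$. If $d_2\ge\eta$, then $\sigma^2\le4m_2$, so $m_2\Xi\ge\eta m_2^2\ge x/(16\eta^3)$. If $d_2<\eta$, then $m_2\ge1/(4\eta^2)$, so $\sqrt{m_2}\le2\Xi$ and $\sigma\le\sqrt{m_2}+\Xi\le3\Xi$. This gives $m_2\Xi\ge x/(12\eta^3)$. By Step 1 and Markov's inequality,
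$$\mathbf P(\sigma>x/\eta,\ m_1\le\eta^{-3})\le128/x.$$

*Step 3: The conditional density.* Given $\lambda_2,\dots,\lambda_p$, the density $f$ of $\lambda_1$ satisfies $(\log f)''\ge-1-\sigma^2$. Consider a point $s$ at which $\sigma\le x/\eta$. Within distance $\eta/(2x)$ of $s$, every gap retains at least half its size, so $(\log f)''\ge-5x^2/\eta^2$. On at least one side of $s$, it follows that $f\ge e^{-5/8}f(s)$ throughout an interval of length $\eta/(2x)$. Thus $f(s)\lesssim x/\eta$, and
$$\mathbf P(\lambda_1\in\mathcal I,\ \sigma\le x/\eta)\lesssim|\mathcal I|\,x/\eta.$$
Adding the bounds from Steps 2 and 3 with $x=\sqrt{\eta/|\mathcal I|}$ completes the proof. $\square$

## 8. The reverse comparison

**Proposition 8.1.** *Suppose that (a) holds, that $\|\Sigma\|_{\rm op}=1$, and that $\operatorname{tr}\Sigma\le r\le n$. For each $t\ge0$ and $\delta\in(0,1]$, outside a negligible event,*
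$$\mathbf P(T_n\le t)-\mathbf P(T_n^*\le t+\delta r^{3/4}\,|X)\lesssim\delta^{-2}n^{-1/2+\epsilon}.$$

*Proof.* We may assume $\delta^2\ge n^{-1/2+\epsilon}$. Put $\delta'=\delta r^{3/4}$, and use the construction of Section 5 with
$$D=(t+\delta')\Sigma^{-1},\qquad\delta_0=\delta'n^{-2/k},\qquad\beta_\pm=\delta'/(4r),\qquad\tau=C_0q^\nu h/\delta_0.$$
These choices give $r\tau\le n^{-\epsilon/3}$. If $T_n\le t$, then $(D\mp S)^{-1}\preceq\Sigma/\delta'$, and so $U_D(S)\le1$. Hence
$$\mathbf P(T_n\le t)\le\mathcal H_0\qquad\text{and}\qquad\mathcal H_n\le\mathbf P(T_n^*\le t+\delta'\,|X).$$

For good $z$, the bounds (5.2) now give $h(z^\top G_\pm z+\|G_\pm\|_{\rm op})\lesssim r\tau$. Since $qr\tau\to0$, the argument following (5.12) applies on all of $|w|\le q$. It shows that $|u^{(l)}(w)|\lesssim\tau(r\tau)^{l-1}$ there, for $1\le l\le4$. The same bounds hold for the derivatives of $\chi\circ u$.

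On this range, $\chi(u(w))=F_D(A+whY)$, both sides being zero if $y>0$. Therefore
$$F_D(A+whY)-F_D(A)=c_1w+c_2w^2+c_3w^3+O(r^3\tau^4w^4),\qquad|w|\le q,$$
where $c_1$ is as in (5.6) and $|c_2|+|c_3|\lesssim r\tau^2$.

Repeat the decomposition (5.8) with this cubic polynomial in place of $\xi$. The event $\{|w_j|>q\}$ is negligible, and $\mathbf Ew_j^4\lesssim1$. So (5.8) becomes an equality, up to $O(r^3\tau^4)$ and a term with negligible absolute expectation. By (5.7), the drift has absolute value $O(\eta_jr\tau^2)$, and $|V_j|\lesssim\eta_j\tau+r\tau^2$. Azuma's inequality shows that, outside a negligible event,
$$|\mathcal H_n-\mathcal H_0|\le L\big(\tau+\sqrt n\,r\tau^2+nr^3\tau^4\big)+1/n\le L\,n^{8/k}\delta^{-2}n^{-1/2}.$$
Since $8/k<\epsilon$, the proposition follows. $\square$

## 9. Background results

**Lemma 9.1 (Stahl [18], rank-one case).** *For $H\in\mathbb S^{p\times p}$ and $z\in\mathbb R^p$, there is a finite positive measure $\pi$ on $[0,\|z\|^2]$ such that $\operatorname{tr}\exp(H+szz^\top)=\int e^{sx}d\pi(x)$ for all $s\in\mathbb R$.*

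**Lemma 9.2 ([15, Theorem 2.2], in the form stated in [14, Section 9]).** *Let $\xi_1,\dots,\xi_n$ be i.i.d. random vectors, and let $s\ge\max(\log n,3)$. Put $\Sigma_\xi=\mathbf E\xi_1\xi_1^\top$ and $b_s=(\mathbf E\|\xi_1\|^{2s})^{1/s}$. There is an absolute constant $C$ such that*
$$\Big(\mathbf E\Big\|\frac1n\sum_{i=1}^n\xi_i\xi_i^\top-\Sigma_\xi\Big\|_{\rm op}^s\Big)^{1/s}\le C\max\bigg\{\sqrt{\frac{s\,b_s\|\Sigma_\xi\|_{\rm op}}n},\ \frac{s\,b_s}n\bigg\}.$$
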